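\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
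\newcommand{\m}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\newcommand{\oK}{{\overline K}}

\title[Deformations of canonical and terminal singularities]
{Deformations of canonical and terminal singularities in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that canonical and terminal singularities are stable under small deformations with perfect residue field of characteristic $p>0$. This holds in every dimension and for every $p$, with no hypothesis on resolution of singularities or on the canonical divisor of the total space. The Cartier index can jump only by a power of $p$. Every power occurs, and jumps occur for 3-folds exactly when $p\le 5$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To study minimal and canonical models in families, one needs to know that their singularities persist under deformation. In characteristic 0 this was proved by Kawamata for canonical singularities \cite{Kaw} and by Nakayama for terminal ones \cite[Chapter VI]{Nak}, building on the work of Siu \cite{Siu}. Pairs are treated in \cite{dFH}.

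The vanishing theorems behind these proofs fail in positive and mixed characteristic. There, Hacon and Witaszek treated $\Q$-factorial terminal 3-folds \cite{HW}, and Bernasconi, Brivio and Filipazzi treated all canonical and terminal 3-folds \cite[Theorem 1.2]{BBF}. Both works require $p>5$ and assume log resolutions of 4-folds. The cases $p\le5$ and higher dimension are left open in \cite{BBF}. For $F$-pure and strongly $F$-regular special fibres see \cite{ST}, and for a recent account of inversion of adjunction in families see \cite[Section 7]{BP}.

We remove the restrictions on the dimension and on $p$, as well as the resolution hypothesis. Throughout, $R$ is an excellent DVR with fraction field $K$ and perfect residue field $k$ of characteristic $p>0$.

\begin{theorem}\label{main}
Let $(X,\Delta)\to\Spec R$ be a family of couples of any dimension, where $\Delta$ is a $\Q$-divisor. If $(X_k,\Delta_k)$ is canonical (resp.\ terminal), then $K_X+\Delta$ is $\Q$-Cartier, and $(X,\Delta)$ and $(X_\oK,\Delta_\oK)$ are canonical (resp.\ terminal).

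If $\Delta$ has Weil index $I_1$ and $K_{X_k}+\Delta_k$ has Cartier index $I_2$, then $K_X+\Delta$ has Cartier index $p^e\operatorname{lcm}(I_1,I_2)$ for some $e\ge0$.
\end{theorem}

For real coefficients we use a log resolution of the special fibre, which exists in dimension at most 3 by \cite{CP}.

\begin{corollary}\label{real}
If $(X_k,\Delta_k)$ has a log resolution, the first paragraph of Theorem \ref{main} holds for $\R$-divisors, with $\R$-Cartier in place of $\Q$-Cartier. In particular, it holds for all families of 3-dimensional couples.
\end{corollary}

\begin{corollary}\label{fano}
Let $X\to\Spec R$ be flat and projective. If $X_k$ is a weak Fano variety (resp.\ a minimal model) with canonical singularities, then so is $X_\oK$, and the two have the same anticanonical (resp.\ canonical) volume. The same holds for terminal singularities.
\end{corollary}

For 3-folds with $p>5$ one has $e=0$ in Theorem \ref{main}. This follows from Serre's condition $(S_3)$ for $X_k$, by a part of the proof in \cite{BBF} that does not use resolution of 4-folds. The same paper has an example with $e=1$ for 4-folds in characteristic 2. We show that both the factor $p^e$ and the bound $p>5$ are optimal.

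\begin{theorem}\label{jump}
Let $k$ be algebraically closed. There are families $X\to\Spec R$, with $R$ of mixed characteristic and $K_{X_k}$ Cartier, of the following kinds.
\begin{enumerate}
\item For every $p$ and $e\ge1$, one with $X_k$ terminal and $K_X$ of Cartier index $p^e$.
\item For each $p\in\{2,3,5\}$, one with $X_k$ a canonical 3-fold and $K_X$ of Cartier index $p$.
\end{enumerate}
\end{theorem}

As in Kawamata's proof, we extend pluricanonical forms from $X_k$. Wronskians replace the vanishing theorems: the Wronskian of forms that extend also extends. Any asymptotic obstruction then gives a real valuation of negative discrepancy on $X_k$. For the terminal case and for the $\Q$-Cartier property we also need the following statement, which would be immediate from a log resolution.

\begin{theorem}[see Corollary \ref{uniform}]\label{lct}
Let $(S,\Delta)$ be a klt pair with rational coefficients, where $S$ is local and essentially of finite type over $k$. For every effective Cartier divisor $H$, the pair $(S,\Delta+\eps H)$ is klt for small $\eps>0$.
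\end{theorem}

\begin{remark}
Our log discrepancy of a real valuation is a form of Temkin's K\"ahler seminorm \cite{Tem}; compare also \cite{Can}. Lemma \ref{extract} adapts Berkovich's proof that the spectrum of a Banach ring is non-empty \cite[Theorem 1.2.1]{Ber}. The bound on cyclic covers in Proposition \ref{numcar} is modelled on the finite degree formula of Xu and Zhuang \cite{XZ}. The examples build on quotient singularities of Artin and Totaro \cite{Art,Tot}. Resolution in large characteristic is announced in \cite{PS}, which also reports a formalised proof in every positive characteristic. We use neither.
\end{remark}

Section \ref{s:prelim} develops the tools on Wronskians and valuations. Section \ref{s:places} proves Theorem \ref{lct}. Section \ref{s:def} proves Theorem \ref{main} and its corollaries, and Section \ref{s:jump} contains the examples.

\section{Preliminaries}\label{s:prelim}

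\subsection{Notation}
\begin{enumerate}
\item We follow \cite{Kol} for pairs and discrepancies $a(E,X,\Delta)$, which are tested on all normal birational models. Canonical pairs have coefficients $\le 1$ and terminal pairs have coefficients $<1$. Outside Corollary \ref{real}, coefficients are rational.
\item A \emph{family of couples} over $R$ is a normal integral scheme $X$, flat and essentially of finite type over $R$, with an effective divisor $\Delta$ having no component in $X_k$. We require that $X_k$ is normal and contains all closed points of $X$. This includes the families of \cite{BBF}. We write $\Delta_k$ for the divisorial restriction.
\item The \emph{Weil index} (resp.\ \emph{Cartier index}) of $D$ is the least $m>0$ such that $mD$ is integral (resp.\ Cartier).
\item Valuations are real, and are trivial on the ground field when there is one. A valuation is \emph{divisorial} if it is a positive multiple of some $\ord_E$.
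\end{enumerate}

\subsection{Wronskians}
Let $L$ be a separable algebraic extension of a rational function field $k_0(x_1,\dots,x_n)$, and let $0\ne\omega\in\Omega^n_{L/k_0}$. For $y\in L^n$ put $J(y)=dy_1\wedge\dots\wedge dy_n/\omega$. Let $D_\beta$ be the Hasse derivatives with respect to $x$, and put $\partial_i=\partial/\partial x_i$. For $m\ge1$ we always write
\[
r=\binom{m+n}{n},\qquad d=\binom{m+n}{n+1}=\frac{rm}{n+1}=\sum_{|\beta|\le m}\beta_1 .
\]
The \emph{Wronskian} of $f=(f_1,\dots,f_r)\in L^r$ is
\[
W_m(f)=J(x)^d\det(D_\beta f_j)_{|\beta|\le m,\ 1\le j\le r}.
\]
A change of separating basis acts on the $D_\beta$ by a block triangular matrix, whose diagonal blocks are symmetric powers of the Jacobian matrix. Hence $W_m$ does not depend on $x$. It has the following properties.

\begin{itemize}
\item[(W1)] $W_m$ is $k_0$-multilinear and $W_m(gf)=g^rW_m(f)$. In characteristic $p$ it is multilinear over $L^q$ for each power $q>m$ of $p$.
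\item[(W2)] $W_1(f_0,\dots,f_n)=f_0^{n+1}J(f_1/f_0,\dots,f_n/f_0)$. If $W_1(f)\neq0$, the monomials of degree $m$ in $f_0,\dots,f_n$ have Wronskian $\pm W_1(f)^d$.
\item[(W3)] Let $\cO$ be a DVR of $L$ that is essentially smooth over $k_0$ or over a DVR of $k_0$. Then $\ord W_m(f)\ge r\min_j\ord f_j-d\ord\omega$. If $\cO\supset k_0$ has separable residue field, then also $\ord W_m(f)\ge\sum_j\ord f_j-d(\ord\omega+1)$.
\end{itemize}

Property (W1) is the Leibniz rule. For (W2), reduce to $f=(1,x_1,\dots,x_n)$, where $(D_\beta x^\alpha)$ is unitriangular. For (W3), compute in \'etale coordinates, taking $x_1$ to be a uniformiser in the second case.

\subsection{Discrepancies of valuations}
Until the end of Section \ref{s:places}, $L$ is a function field of transcendence degree $n$ over the perfect field $k$. For a valuation $w$ of $L$ define
\[
\ld_\omega(w)=\sup_x\, w\big(x_1\cdots x_n/J(x)\big),\qquad
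a_\omega(w)=\sup_{x\in\cO_w^n}-w(J(x)),
\]
where $x$ runs through separating bases. Clearly $a_\omega\le\ld_\omega$. If $w$ is monomial in \'etale coordinates $x$, the first supremum is attained at $x$, because the operators $x_i\partial_i$ do not decrease $w$. We have $a_\omega(\ord_E)=\ord_E\omega=\ld_\omega(\ord_E)-1$.

For a pair $(S,\Delta)$ with function field $L$ and $I(\dv\omega+\Delta)=\dv\eta$, we put
\[
\ld(w,S,\Delta)=\ld_\omega(w)-w(\eta)/I,\qquad a(w,S,\Delta)=a_\omega(w)-w(\eta)/I .
\]

\begin{lemma}\label{approx}
Let $w$ be a non-trivial valuation with $a_\omega(w)<\infty$.
\begin{enumerate}
\item Either $w$ is divisorial, or its value group is dense and $\ld_\omega(w)=a_\omega(w)$.
\item $w(W_m(f))\ge\sum_jw(f_j)-d\ld_\omega(w)$ for all $m$ and $f$.
\item Let $B\subset L$ be a local $k$-algebra, essentially of finite type and dominated by $w$. Suppose that $I\ld_\omega(w)<w(g_j)$ for an integer $I\geq1$ and finitely many $g_j\in L^\times$. Then some divisorial valuation dominates $B$ and satisfies the same inequalities.
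\end{enumerate}
\end{lemma}

\begin{proof}
(1) Multiplying the $x_i$ by $p$-th powers does not change $x_1\cdots x_n/J(x)$. Hence $\ld_\omega(w)$ is finite, and it equals $a_\omega(w)$ if the value group is dense.

Choose $x$ computing $\ld_\omega(w)$ up to $\eps$. Replacing $x_i$ by $f$ in the supremum gives $w(x_i\partial_if)\ge w(f)-\eps$. Write $f=\sum_{0\le\alpha_i<p}f_\alpha^px^\alpha$. The operator $\prod_i(1-(x_i\partial_i-\alpha_i)^{p-1})$ projects onto the term of index $\alpha$, so
\begin{equation}\label{orth}
w(f_\alpha^px^\alpha)\ge w(f)-\delta,\qquad \delta=n(p-1)\eps .
\end{equation}
If $w$ is discrete with residue field $\kappa$, this makes $\cO_w$ finite over $\cO_w^p$. Thus $p^n=p[\kappa:\kappa^p]$. So $\kappa$ has transcendence degree $n-1$, and $w$ is divisorial.

(2) Let $c_j$ be the supremum of $w(f)-w(x^\beta D_\beta f)$ over $f\ne0$ and $|\beta|\le j$. Then $c_0=0$. Taking the Taylor series of $\sum f_\alpha^px^\alpha$ and using \eqref{orth}, we get $c_j\le\delta+pc_{\lfloor j/p\rfloor}$. By induction $c_j\le(2j-1)\delta$ for $j\ge1$. Therefore
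\begin{equation}\label{taylor}
w(x^\beta D_\beta f)\ge w(f)-2\delta|\beta| .
\end{equation}
Now expand the determinant and let $\eps\to0$.

(3) We may assume that the value group is dense. Choose $c\in L$ with $2\delta<w(c)<3\delta$ and put $u=c^nx_1\cdots x_n/J(x)$. For small $\eps$ we have $w(g_j/u^I)>0$. Enlarge $B$ so that it contains the $g_j/u^I$ and has fraction field $L\neq B$. By (1), it suffices to find a discrete valuation $v$ dominating $B$ with $\ld_\omega(v)\le v(u)$.

Let $\tau\colon L\to L[[z_1,\dots,z_n]]$ be the Taylor map with $\tau(x_i)=x_i(1+cz_i)$. By \eqref{taylor}, the coefficients of $\tau(f)/f-1$ lie in $\m_w$ and tend to $0$. Write $L=k(x)(\theta)$ with $P(x,\theta)=0$, where $P$ is irreducible and $P'=\partial P/\partial\theta$ is non-zero. Write $c$, the $x_i$, and generators of a finite type model of $B$ as fractions of polynomials in $x,\theta$. Let $\mathcal Q$ be the finite set consisting of these polynomials and $P'$.

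Choose $b\in L^\times$ with $w(b)\gg0$, and then a long truncation $\theta_1\in L[z]$ of $\tau(\theta)$. With $Y$ a variable, we have
\[
\frac{P(\tau x,\theta_1+bY)}{bP'(x,\theta)}\in Y+\m_w[z,Y],\qquad
\frac{Q(\tau x,\theta_1+bY)}{Q(x,\theta)}\in 1+\m_w[z,Y]\quad(Q\in\mathcal Q).
\]
Only finitely many elements of $\m_w$ appear here. Choose a discrete valuation $w'$ of $L$ that dominates $B$ and is positive on them. By Hensel's lemma, the first polynomial has a root $Y$ in the $\m_{w'}$-adic completion of $\cO_{w'}[z]$. This gives an embedding $\iota$ of $L$ in the fraction field of that completion, with $\iota(x_i)=x_i(1+cz_i)$.

Let $v$ be the pull-back of the Gauss valuation under $\iota$. By the conditions on $\mathcal Q$, it dominates $B$ and agrees with $w'$ on $c$ and the $x_i$. The chain rule $\partial_{z_i}\iota(f)=cx_i\,\iota(\partial_if)$ gives $v(cx_i\partial_if)\ge v(f)$. Hence $\ld_\omega(v)\le v(u)$.
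\end{proof}

\subsection{Order functions}\label{ss:order}
Let $G\subset L$ be a $k$-subalgebra with fraction field $L$. An \emph{order function} is a map $\nu\colon G\to\R\cup\{\infty\}$ with $\nu(0)=\infty$, $\nu(k^\times)=0$ and
\[
\nu(f+g)\ge\min\{\nu(f),\nu(g)\},\qquad\nu(fg)\ge\nu(f)+\nu(g).
\]
It is \emph{homogeneous} if $\nu(f^j)=j\nu(f)$ for all $f,j$. For any $\nu$, the limit $\hat\nu(f)=\lim\nu(f^j)/j$ is a homogeneous order function with $\hat\nu\ge\nu$.

Fix $I\ge1$ and a finite non-empty set $\Sigma\subset L^\times$ such that $W_1(f)^Ig\in G$ for all $f\in G^{n+1}$ and $g\in\Sigma$. Put $w(\Sigma)=\min_{g\in\Sigma}w(g)$. Fix also $h_0=J(x)^Ig_0\in G$, where $x$ is a separating basis in $G$ and $g_0\in\Sigma$. We consider three conditions, each required for all $g\in\Sigma$ and all tuples $f$ in $G$:
\begin{align*}
(A_c)&\qquad \nu(W_1(f)^Ig)\ge I\big((n+1)\min\nu(f_j)-c\big);\\
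(L_c)&\qquad \nu(W_1(f)^Ig)\ge I\big(\textstyle\sum\nu(f_j)-c\big);\\
(H_c)&\qquad W_m(f)g^{d/I}\in G\text{ and }\nu(W_m(f)g^{d/I})\ge\textstyle\sum\nu(f_j)-dc\text{ whenever }I\mid d.
\end{align*}
By (W2), a valuation $w$ satisfies $(A_c)$ exactly when $a_\omega(w)-w(\Sigma)/I\le c$. It satisfies $(L_c)$ exactly when $\ld_\omega(w)-w(\Sigma)/I\le c$.

\begin{lemma}\label{extract}
\leavevmode
\begin{enumerate}
\item If $\nu$ satisfies $(H_c)$, then $\hat\nu$ satisfies $(L_c)$.
\item Let $\nu$ be homogeneous and let $h\in h_0G$ have $\nu(h)<\infty$. Assume that $\nu$ satisfies $(L_c)$, or that it satisfies $(A_c)$ and $\nu(h)>0$. Then some valuation $w\ge\nu$ with $w(h)=\nu(h)$ satisfies the same condition.
\item Let $w_j$ be valuations satisfying $(L_{c_j})$, with $c_j\to c$. Assume that they are pointwise bounded below on $G$ and that $w_j(h_0)$ is bounded. Then their limit along any free ultrafilter is a valuation satisfying $(L_c)$.
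\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\lambda_j<\hat\nu(f_j)$, then $\nu(f^\alpha)\ge\alpha\cdot\lambda-O(1)$ for all $\alpha$. Apply $(H_c)$ to the monomials of degree $m$. By (W2),
\[
\tfrac dI\,\hat\nu(W_1(f)^Ig)\ge d\textstyle\sum\lambda_j-O(r)-dc .
\]
We conclude because $r/d\to0$.

(2) For $b\in G$ with $\nu(b)<\infty$, the increasing limit $\nu_b(f)=\lim_j(\nu(fb^j)-j\nu(b))$ is a homogeneous order function. It has $\nu_b\ge\nu$ and $\nu_b(bf)=\nu(b)+\nu_b(f)$, and by (W1) it inherits $(A_c)$ or $(L_c)$.

Consider the homogeneous order functions $w\ge\nu$ that satisfy the given condition and have $w(hf)=\nu(h)+w(f)$ for all $f$. This set contains $\nu_h$. It is stable under suprema of chains and under $w\mapsto w_b$. A maximal element $w$ has $w_b=w$ whenever $w(b)<\infty$, so it is multiplicative.

It remains to show that the prime ideal $\mathfrak p=\{w=\infty\}$ is zero. Note that $h_0\notin\mathfrak p$. We claim that $f\in\mathfrak p\cap k[x]$ implies $\partial_if\in\mathfrak p$. Under $(L_c)$, test the tuple $(1,x_1,\dots,x_n)$ with $x_i$ replaced by $f$. Under $(A_c)$, test $(h^N,h^Nx_1,\dots,h^Nx_n)$ with $h^Nx_i$ replaced by $f$, where $p\mid N$. Its Wronskian is $h^{Nn}J(x)\partial_if$, so $w(\partial_if)\ge Nw(h)-O(1)$, and the claim follows.

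A non-zero element of least degree in $\mathfrak p\cap k[x]$ would thus be a $p$-th power, which is absurd. As $L$ is algebraic over $k(x)$, we get $\mathfrak p=0$.

(3) The limit is a multiplicative order function that satisfies $(L_c)$ and is finite on $h_0$. The argument just given shows that it is a valuation.
\end{proof}

\section{Log canonical places without resolutions}\label{s:places}

We show that suitable minima of $\ld_\omega$ are attained by divisors. We extend valuations one variable at a time and bound the ramification at each step.

Let $C$ be an \'etale $k[x_1,\dots,x_n]$-algebra with fraction field $L$ and $J(x)\in C^\times$. Let $y_1,\dots,y_n\in C$ be a transcendence basis and put $F_i=k(y_1,\dots,y_i)$. Let $\Sigma\subset C\setminus\{0\}$ be a finite set containing $1$, and put
\[
\Lambda(v)=\ld_\omega(v)-v(\Sigma).
\]
For a valuation $\xi$ of $F_i$, let $\psi(\xi)$ be the infimum of $\Lambda$ over the extensions of $\xi$ to $L$. If $\xi$ is divisorial, then by Lemma \ref{approx}(3) the divisorial extensions give the same infimum.

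\begin{proposition}\label{minimum}
Let $\xi_*$ be a divisorial valuation of $F_{i_0}$. Assume that, on the extensions of $\xi_*$, the function $\Lambda$ is bounded below and tends to $\infty$ as $\min_jv(y_j)\to-\infty$. Then $\psi(\xi_*)$ is attained by a divisorial valuation.
\end{proposition}

\subsection{Linear systems on a divisor}
Let $v$ be a divisorial valuation of $L$ with residue field $\kappa$ and uniformiser $\pi$. Write $\tilde f$ for the initial form of $f$ in $\gr L=\kappa[\tilde\pi^{\pm1}]$. Complete $\pi$ to \'etale coordinates $z$ by lifting a separating basis of $\kappa$. Define a form on $\kappa(\tilde\pi)$ by $\tilde\omega=d\tilde z_1\wedge\dots\wedge d\tilde z_n/\widetilde{J(z)}$.

The Hasse derivatives in $z$ induce those in $\tilde z$. So $W_m(\tilde f)$ is the class of $W_m(f)$ in degree $\sum v(f_j)-d\ld_\omega(v)$. In particular, $\tilde\omega$ does not depend on $z$. Let $\tilde\Sigma$ consist of the $\tilde g$ with $g\in\Sigma$ and $v(g)=v(\Sigma)$. For a valuation $u$ of $\kappa(\tilde\pi)$ put $\tilde\Lambda(u)=\ld_{\tilde\omega}(u)-u(\tilde\Sigma)$.

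\begin{definition}
A \emph{system of level $i$ and constant $a>0$} is an increasing family $(V_N)_{N\in\R_{\ge0}}$ of graded $\gr F_i$-submodules of $\gr L$ such that $1\in V_0$, $V_NV_{N'}\subset V_{N+N'}$, $\gr C\subset\bigcup V_N$, and
\[
W_m(V_{N_1},\dots,V_{N_r})\,g^d\subset V_{N_1+\dots+N_r+da}\qquad(m\ge1,\ g\in\tilde\Sigma).
\]
Its \emph{volume} is the supremum of $\lim_j\rk(U^j)/(jN)^{n-i}$ over all $N>0$ and all finitely generated graded submodules $U\subset V_N$. We write $\cU(V)$ for the set of valuations $u$ of $\kappa(\tilde\pi)$ with $\tilde\Lambda(u)\le a$ and $u\ge-N$ on $V_N$ for all $N$.
\end{definition}

\begin{lemma}\label{saturate}
Let $V^+_N$ be spanned by the homogeneous $f\in\bigcup_{N'}V_{N'}$ with $u(f)\ge-N$ for all $u\in\cU(V)$. Then $V^+$ is a system with the same level, constant and volume as $V$.
\end{lemma}

\begin{proof}
It is a system containing $V$ by Lemma \ref{approx}(2). The order function $\nu(f)=-\inf\{N:f\in V_N\}$ on $\bigcup V_N$ satisfies $(H_a)$ with $I=1$. Choose $h_0$ homogeneous, say $h_0\in V_{N_0}$. For homogeneous $f\in V^+_N$, Lemma \ref{extract} with $h=h_0f$ gives $\hat\nu(h_0f)\ge-N-N_0$.

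So if $U\subset V_N^+$ is finitely generated, then $(h_0U^j)^l\subset V_{l(jN+N_0+1)}$ for $l\gg0$. Letting $j\to\infty$ shows that $\vol V\ge\vol V^+$.
\end{proof}

\subsection{Proof of Proposition \ref{minimum}}
By descending induction on $i\ge i_0$ we find an integer $M_i$ and a real $c_i>0$ with the following property. Every divisorial extension $\xi$ of $\xi_*$ to $F_i$ has a divisorial extension $v$ to $L$ such that:
\begin{itemize}
\item[(a)] $\Lambda(v)=\psi(\xi)$;
\item[(b)] $M_i\,v(L^\times)\subset\xi(F_i^\times)$;
\item[(c)] every system for $v$ of level $i$ and constant $a$ has volume at least $c_ia^{i-n}$.
\end{itemize}
For $i=n$ there are finitely many extensions, and we take $M_n=[L:F_n]!$ and $c_n=1$.

Let $i<n$. Put $F=F_i$, $y=y_{i+1}$, $e=n-i$ and $M=M_{i+1}$. Rescale so that $\xi(F^\times)=\Z$. None of the constants below depends on $\xi$.

We use MacLane's description of the divisorial extensions $\xi'$ of $\xi$ to $F(y)$; see \cite{Mac} and \cite[Chapter 4]{Rut}. For each $\xi'$ there are a monic $\phi\in F[y]$, of some degree $\mu$, and $\gamma_0\in\Q\cup\{-\infty\}$ with the following properties.
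\begin{itemize}
\item For real $\gamma\ge\gamma_0$, the formula $\xi_\gamma(\sum a_j\phi^j)=\min(\xi'(a_j)+j\gamma)$, where $\deg a_j<\mu$, defines a valuation. We have $\xi'=\xi_\gamma$ for a rational $\gamma>\gamma_0$.
\item For $\gamma>\gamma_0$, $\gr F[y]=\Theta[\tilde\phi]$ is a polynomial ring over a graded field $\Theta$ of rank $\mu$ over $\gr F$. The degrees occurring in $\Theta$ form a group $\frac1b\Z$ with $b\mid\mu$.
\item If $\mu=1$, then $\gamma_0=-\infty$. Otherwise $\gamma_0\in\frac1b\Z$, and $\xi_{\gamma_0}$ has such a description with smaller $\mu$.
\item For irrational $\gamma>\gamma_0$, the only extension of $\xi$ with value $\gamma$ on $\phi$ is $\xi_\gamma$.
\end{itemize}

\emph{Step 1: a volume estimate.}
Let $\gamma>\gamma_0$ be rational and let $v$ be the extension of $\xi_\gamma$ given by induction. Let $z$ be $\phi$ or $\phi^{-1}$. Let $V$ be a system of level $i$ and constant $a$ that contains $\tilde z$. We claim that if $\delta>0$ and $u(\tilde z)\ge-\delta$ for all $u\in\cU(V)$, then
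\begin{equation}\label{volume}
\vol V\ge c\,\mu\,\delta^{-1}(a+\delta)^{1-e}
\end{equation}
for a constant $c>0$.

By Lemma \ref{saturate} we may assume that $\tilde z\in V_\delta$ and $\Theta\subset V_0$. Put $V'_N=\gr F(y)\cdot V_N$. Given $m$, choose a power $q$ of $p$ with $m<q\le pm$. Over its $q$-th powers, $\gr F(y)$ is spanned by the $\Theta\tilde z^j$ with $0\le j<q$. Since $rq\le p(n+1)d$, (W1) shows that $V'$ is a system of level $i+1$ and constant $a'=a+p(n+1)\delta$.

By (c), there is a finitely generated $U\subset V_N$ such that, for large $j$, the span of $U^j$ over $\gr F(y)$ has rank at least $\frac12c_{i+1}(jN/a')^{e-1}$. Replacing $U$ by a power, assume $N\ge\delta$. Put $l=\lfloor N/\delta\rfloor$ and
\[
U_1=U\cdot(\Theta+\Theta\tilde z+\dots+\Theta\tilde z^l)\subset V_{2N}.
\]
Then $\rk U_1^j\ge\frac12\mu jl\,c_{i+1}(jN/a')^{e-1}$, which gives \eqref{volume}.

\emph{Step 2: moving $\gamma$.}
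We find constants $\lambda_\mu$ and $\lambda'_\mu$, with $\lambda_\mu\to0$ as $\mu\to\infty$, such that for all rational $\gamma>\gamma_0$ and $\theta>0$
\begin{equation}\label{lip}
\psi(\xi_{\gamma-\theta})\le\psi(\xi_\gamma)+\lambda_\mu\theta\quad\text{if }\gamma-\theta\ge\gamma_0,
\qquad
\psi(\xi_{\gamma+\theta})\le\psi(\xi_\gamma)+\lambda'_\mu\theta .
\end{equation}

Keep $v$ and $z$ as in Step 1. Let $C_F=C\otimes_{k[y_1,\dots,y_i]}F$ and $G=C_F[z]$. Fix once and for all a normal projective compactification $Y$ of $\Spec C_F$ over $F$. Let $D$ be the reduced divisor $Y\setminus\Spec G$. For $f\in G$, let $\deg f$ be the least integer $N\ge0$ with $f\in H^0(Y,ND)$.

The components $E$ of $D$ that meet $\Spec C_F$ have $\Lambda(\ord_E)=1$, and the other components are fixed. So there is a constant $a>0$ with
\[
\deg(W_m(f)g^d)\le\textstyle\sum\deg f_j+da\qquad(g\in\Sigma).
\]
The initial forms of elements of degree $\le N$ therefore span a system $V$ of level $i$ and constant $a$. We have $\rk V_N\le h^0(Y,\lfloor N\rfloor D)$. So $\vol V$ is bounded by a constant if $z=\phi$, and by a function of $\mu$ if $z=\phi^{-1}$.

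Let $\deg\tilde f$ be the least $N$ with $\tilde f\in V_N$, and put $\delta=\lim_j\deg(\tilde z^j)/j$. Every number larger than $\delta$ may be used in \eqref{volume}. Hence $\delta$ is bounded below by a positive function of $\mu$, which for $z=\phi$ tends to $\infty$ with $\mu$.

For $s\ge0$ define an order function on $G$ by
\[
\nu_s(f)=\sup_{f=\sum f_j}\ \min_j\big(v(f_j)-s\deg f_j\big).
\]
It restricts to $\xi$ on $F$. By multilinearity it satisfies $(H_{\Lambda(v)+sa})$ with $I=1$. Put $d_0(f)=v(f)$ and $d_N(f)=\sup\{v(f-g):\deg g<N\}$ for $N\geq1$. Then
\[
\nu_s(f)=\min_{0\le N\le\deg f}\big(d_N(f)-sN\big).
\]
For one inequality, collect the terms of degree $<N$ in a decomposition of $f$. For the other, write $f$ as a telescoping sum of nearly optimal approximations. Taking $N=\deg\tilde f$ gives $\nu_s(f)\le v(f)-s\deg\tilde f$. So $s\mapsto\hat\nu_s(z)$ is concave, and
\[
v(z)-s\deg z\le\hat\nu_s(z)\le v(z)-s\delta .
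\]
It is therefore continuous and strictly decreasing. It equals $v(z)-\theta$ for some $s\le\theta/\delta$.

Choose $s_j\nearrow s$ with $\hat\nu_{s_j}(z)$ irrational. Apply Lemma \ref{extract} with the unit $h_0=J(x)$ and with $h=z$. We get valuations $w_j\ge\nu_s$ extending $\xi$, with $\Lambda(w_j)\le\Lambda(v)+sa$ and $w_j(z)=\hat\nu_{s_j}(z)$. As $w_j(\phi)$ is irrational, $w_j$ extends $\xi_{w_j(\phi)}$. A limit of the $w_j$ extends $\xi_{\gamma-\theta}$ if $z=\phi$, and $\xi_{\gamma+\theta}$ if $z=\phi^{-1}$. It has $\Lambda\le\Lambda(v)+a\theta/\delta$. This proves \eqref{lip}.

\emph{Step 3: proof of (a) and (b).}
By induction, for rational $\gamma\geq\gamma_0$ we have
\begin{equation}\label{integral}
M\psi(\xi_\gamma)\in\tfrac1b\Z+\Z\gamma .
\end{equation}
Choose $\mu_0\ge2$ with $\lambda_\mu<1/M$ for all $\mu\ge\mu_0$.

Suppose that $\mu\ge\mu_0$, and write $\frac1b\Z+\Z\gamma=\frac1{b'}\Z$. Move from $\gamma$ to $\gamma_0$ in steps of length $1/b'$. Each step changes $\psi$ by an element of $\frac1{Mb'}\Z$ that is smaller than $\frac1{Mb'}$. So $\psi(\xi_{\gamma_0})\le\psi(\xi_\gamma)$. Hence, to compute $\psi(\xi)=\inf_{\xi'}\psi(\xi')$, it suffices to consider $\mu<\mu_0$.

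Suppose that $\mu<\mu_0$. Consider $\chi(t)=Mb\,\psi(\xi_{t/b})$ for rational $t>b\gamma_0$. By \eqref{lip} it is Lipschitz, with a uniform integer constant $\lambda$. By \eqref{integral}, $\chi(t)\in\Z+\Z t$. So the line through the points of its graph over two Farey neighbours has integer coefficients. The graph thus lies in the locally finite union of the lines with integer coefficients and slope in $[-\lambda,\lambda]$. Therefore $\chi$ extends to a continuous piecewise affine function with integer slopes, whose break points have denominators at most $2\lambda$.

Put $M'=\mu_0!\,(2\lambda)!$. It follows that we need only consider $\gamma\in\frac1{M'}\Z$, using \eqref{lip} at the end point $\gamma_0$. The corresponding values of $\psi$ lie in $\frac1{MM'}\Z$ and are bounded below, so the infimum is attained.

Choose a minimiser with $\mu$ as small as possible. For its polynomial $\phi$, take the least minimising $\gamma$. This exists and exceeds $\gamma_0$: if $\mu>1$ this follows from the minimality of $\mu$ and \eqref{lip}, and if $\mu=1$ from the growth assumption on $\Lambda$. It is a break point, so $\gamma\in\frac1{M'}\Z$ and
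\begin{equation}\label{gap}
\psi(\xi_{\gamma-\theta})\ge\psi(\xi_\gamma)+\theta/M\qquad\text{for small rational }\theta>0 .
\end{equation}
The extension $v$ of $\xi_\gamma$ given by induction satisfies (a) and (b) with $M_i=MM'$.

\emph{Step 4: proof of (c).}
By \eqref{volume}, it suffices to show that $u(\tilde\phi)\ge-Ma$ for all $u\in\cU(V)$. Otherwise there is a valuation $u$, zero on the non-zero homogeneous elements of $\gr F$, with
\[
u(\tilde\phi)<0,\qquad\tilde\Lambda(u)<-u(\tilde\phi)/M .
\]
By Lemma \ref{approx}(3) we may take $u$ divisorial. Its restriction to $\kappa$ is non-trivial, hence divisorial.

By resolution of surfaces, there is a 2-dimensional regular local ring of $L$ that dominates $\cO_\xi$ and has parameters $\pi,\zeta$ such that $v$ is a multiple of $\ord_\pi$ and $u|_\kappa$ is a multiple of $\ord_{\tilde\zeta}$. Let $v_\eps$ be the monomial valuation with $v_\eps(\pi)=v(\pi)+\eps u(\tilde\pi)$ and $v_\eps(\zeta)=\eps u(\tilde\zeta)$. For each $f\in L^\times$ we have $v_\eps(f)=v(f)+\eps u(\tilde f)$ when $\eps>0$ is small.

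Complete $\pi,\zeta$ to \'etale coordinates. These compute both $\ld_\omega(v)$ and $\ld_\omega(v_\eps)$, so $\Lambda(v_\eps)\le\Lambda(v)+\eps\tilde\Lambda(u)$. Also, $v_\eps$ extends $\xi$. Put $\theta=-\eps u(\tilde\phi)$. Then $v_\eps$ extends $\xi_{\gamma-\theta}$ for small irrational $\theta$, and by continuity for all small $\theta$. This contradicts \eqref{gap}.\qed

\subsection{Perturbing plt pairs}

\begin{theorem}\label{place}
Let $(S,\Delta)$ be a pair essentially of finite type over $k$. Let $w$ be a non-trivial valuation centred on $S$ with $\ld(w,S,\Delta)\le0$. Then some divisor $E$ with the same centre has $a(E,S,\Delta)\le-1$.
\end{theorem}

\begin{proof}
Let $(B,\m)$ be the local ring of the centre. Choose $\omega$ so that $I(\dv\omega+\Delta)=\dv\eta$ with $\eta\in\m$, and scale $w$ so that $w(\eta)=1$. Let $y_1,\dots,y_{i_0-1}\in B$ lift a transcendence basis of $B/\m$. Put $y_{i_0}=\eta$, and complete these to a transcendence basis in $B$. Then $\xi_*=w|_{F_{i_0}}$ is the $\eta$-adic valuation.

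Let $B_1$ be a finite type model of $B$ containing the $y_j$. Choose non-zero generators $b_j$ of $\m\cap B_1$ such that $B_1$ is integral over $F_{i_0-1}[b_1,b_2,\dots]$. Any extension of $\xi_*$ that is positive on all $b_j$ then dominates $B$.

Choose $C\supset B_1[1/\eta]$ as at the start of this section. Choose a finite set $\Sigma_0\subset C\cap\cO_w$ of non-zero elements that generates $C$ over $k[\eta^{\pm1}]$ and contains $1$ and the $b_j^N/\eta$, for some large $N$. Put $\tau(v)=-v(\Sigma_0)\ge0$ and $\Sigma=\{g^P:g\in\Sigma_0\}$, so that $\Lambda=\ld_\omega+P\tau$.

On extensions of $\xi_*$, each $f\in C$ satisfies $v(f)\ge-c_f(1+\tau(v))$ for some $c_f$. Taking $f=x_1\cdots x_n/J(x)$ gives a bound of the same form for $\ld_\omega$. So for large $P$ Proposition \ref{minimum} applies, and $\Lambda(v)\le1/I$ forces $\tau(v)<1$.

We have $\Lambda(w)\le1/I$. A divisorial minimiser $v$ therefore has $\ld_\omega(v)\le1/I=v(\eta)/I$ and $v(b_j)>0$ for all $j$.
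\end{proof}

\begin{corollary}\label{uniform}
Let $(S,\Delta)$ be plt, where $S=\Spec B$ is local and essentially of finite type over $k$. Let $g\in L^\times$ have a pole along every component of $\lfloor\Delta\rfloor$. Then for small $\eps>0$ we have $a(E,S,\Delta)+1>\eps\ord_Eg$ for all divisors $E$ over $S$.
\end{corollary}

\begin{proof}
Otherwise there are divisorial $v_j$ and $\eps_j\to0$ with $\ld(v_j,S,\Delta)\le\eps_jv_j(g)$. The hypotheses force $v_j(g)>0$. Use Section \ref{ss:order} with $G=B$ and $\Sigma=\{\eta\}$, which is allowed by (W3). Choose $0\ne h\in h_0B$ divisible by a numerator and a denominator of $g$, and scale so that $v_j(h)=1$.

By Lemma \ref{extract}(3), a limit $w$ is a valuation with $w(h)=1$, $w(g)\ge0$ and $\ld(w,S,\Delta)\le0$. By Theorem \ref{place}, its centre is a generic point of $\lfloor\Delta\rfloor$. Then $w(g)<0$, a contradiction.
\end{proof}

\section{Deformations in positive and mixed characteristic}\label{s:def}

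\subsection{The local setting}\label{ss:local}
Theorem \ref{main} is \'etale local at the points of $X_k$. Lift a separating Noether normalisation of a finite type model of $X_k$ to functions $x_1,\dots,x_n$ on $X$. They define a quasi-finite map to $\mathbb A^n_R$. After \'etale localisation we may therefore assume:
\begin{itemize}
\item $X=\Spec A$ is local, with special fibre $S=\Spec B$;
\item there is a finite morphism $\rho\colon X\to\Spec A_0$, where $A_0$ is local and essentially \'etale over $R[x_1,\dots,x_n]$, and $\rho$ is \'etale at the generic point of $S$.
\end{itemize}
We write $\bar f$ and $D_S$ for restrictions to $S$. Take $\omega=dx_1\wedge\dots\wedge dx_n$ and $K_X=\dv\omega$. The scheme $X$ is smooth over $R$ at the codimension 1 points of $S$, hence also at those of $X$. Thus $K_X\ge0$ and $(K_X)_S=K_S$. Wronskians commute with restriction to $S$.

We will make finite base changes. Let $R'$ be the normalisation of $R$ in a finite extension $K'$ of $K$. As $k$ is perfect, the closed fibres of $X'=X\otimes_RR'$ are \'etale over $S$. So $X'$ is normal, and its local rings at closed points are families of the same kind.

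Every divisor over $X_\oK$ comes from a divisor over some $X'$ with the same discrepancy, whose residue field is separable over $K'$. Given a divisor $E$ over $X$, for suitable $K'$ there is a divisor $E'$ over $X'$ lying above $E$ whose local ring is essentially smooth over $R'$. For vertical $E$ this is Epp's theorem \cite{Epp}. The canonical module of a normalisation is smaller by the conductor. So if $K_X+\Delta$ is $\Q$-Cartier and $E$ has negative discrepancy, then so does $E'$.

\begin{lemma}\label{norm}
Let $E$ be a divisor over $X$. There is a constant $C_E$ such that every effective $\Q$-divisor $T$ on $X$ not containing $S$ satisfies
\[
\ord_E(\rho^*\rho_*T)\le C_E\mult(\rho_*T_S),
\]
where the multiplicity is taken at the closed point of $\Spec(A_0\otimes k)$. Moreover, $T\le\rho^*\rho_*T\sim_\Q0$.
\end{lemma}

\begin{proof}
We may assume that $T$ is integral. Let $f\in A_0$ be an equation of $\rho_*T$. By the projection formula, $\bar f$ is an equation of $\rho_*T_S$. Let $\mathfrak p$ be the centre of $E$ on $A_0$. By Izumi's theorem \cite{Ree}, $\ord_Ef\le C_E\mult_{\mathfrak p}f$. Finally, $\mult_{\mathfrak p}f\le\mult f\le\mult\bar f$.
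\end{proof}

\subsection{Extension from the special fibre}

\begin{proposition}\label{extension}
Assume that $(S,\Delta_S)$ is canonical. Choose $I$ and $\eta\in A$ such that $I\Delta$ is integral and $I(K_S+\Delta_S)=\dv\bar\eta$. For every $\eps>0$ there is an effective $T\sim_\Q K_X+\Delta$, not containing $S$, with $T_S\le\eps\dv\bar\eta$.

Suppose in addition that $K_X+\Delta$ is $\Q$-Cartier. Let $E$ be an exceptional divisor whose local ring is essentially smooth over $R$ and whose centre is not a divisor of $S$. Then we can also arrange that $a(E,X,\Delta)+\ord_ET\ge0$.
\end{proposition}

\begin{proof}
We take orders along all prime divisors of $X$, and in the second case also along $E$, where $\Delta$ has coefficient $0$. With this convention put
\[
M=I(\dv\omega+\Delta)-\dv\eta,\qquad\cR_s=\{f\in\Frac A:\dv f+sM\ge0\}\quad(s\in\Z_{\ge0}).
\]
Since $M_S=0$, the restriction of $\cR_s$ to $S$ is an ideal $\fb_s\subset B$, and $\fb_s\fb_{s'}\subset\fb_{s+s'}$. At a codimension 1 point of $S$, the scheme $X$ is regular and $E$ imposes no condition. So $\fb_1$ is the unit ideal there. For $f\in B$ define
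\[
\nu(f)=\sup\{s/j:f^j\in\fb_s\}.
\]
It suffices to show that $\nu(\bar\eta)=\infty$. Indeed, if $f\in\cR_s$ restricts to $\bar\eta^j$ with $j/s\le\eps$, then the part of $(\dv f+sM)/(Is)$ on $X$ is the required $T$.

Suppose that $\nu(\bar\eta)<\infty$. Let $f_0,\dots,f_n\in B$ and $\lambda<\min\nu(f_i)$. There are $s,j$ with $s/j>\lambda$ and $f_i^j\in\fb_s$ for all $i$. Every monomial of degree $m=j(l+n)$ in the $f_i$ then lies in $\fb_{ls}$. This gives the inequality for sums, and it follows that $\nu$ is a homogeneous order function.

Lift these monomials to $\cR_{ls}$, and choose $l$ so that $I\mid d$. By (W3), the Wronskian of the lifts, multiplied by $\eta^{d/I}$, lies in $\cR_{rls+d/I}$. By (W2),
\[
\big(W_1(f)^I\bar\eta\big)^{d/I}\in\fb_{rls+d/I}.
\]
Letting $l\to\infty$ gives $\nu(W_1(f)^I\bar\eta)\ge I(n+1)\lambda+1$. So $\nu$ satisfies $(A_{-1/I})$ for $\Sigma=\{\bar\eta\}$. Taking $f=(1,\bar x)$ shows that $\nu(\bar\eta)\ge1$.

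Lemma \ref{extract}(2), with $h=h_0=\bar\eta$, gives a valuation $w\ge\nu$ with $a(w,S,\Delta_S)<0$. As the pair is log canonical, Lemma \ref{approx}(1) and (3) show that $w$ is divisorial. As the pair is canonical, $w$ is centred at a codimension 1 point of $S$. This contradicts $w(\fb_1)\ge1$.
\end{proof}

\begin{proposition}\label{klt}
Let $\Gamma\ge0$ be a $\Q$-divisor on $X$, not containing $S$, with $K_X+\Gamma$ $\Q$-Cartier. If $(S,\Gamma_S)$ is log canonical (resp.\ klt), then so is $(X_\oK,\Gamma_\oK)$.
\end{proposition}

\begin{proof}
Write $I(K_X+\Gamma)=\dv\eta$. Let $E$ be a divisor over $X_\oK$ with log discrepancy $c$. After a base change, it is a divisor over $X_K$ with separable residue field.

For $b\in B$ put $\nu(b)=\sup\{\ord_Ef:f\in A,\ \bar f=b\}$. By Lemma \ref{norm}, this is an order function and $\hat\nu(b)<\infty$ for $b\ne0$. By (W3), it satisfies $(H_c)$ for $\Sigma=\{\bar\eta\}$. Lemma \ref{extract} gives a valuation $w$ centred on $S$ with $\ld(w,S,\Gamma_S)\le c$. So $c\ge0$ by Lemma \ref{approx}(3).

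In the klt case, Corollary \ref{uniform} lets us apply this to $\Gamma+\eps\dv\eta$, so $c\ge\eps\ord_E\eta$. If $\ord_E\eta=0$, then $c=\ord_E\omega+1\ge1$.
\end{proof}

\subsection{A criterion for being $\Q$-Cartier}
The next result replaces the condition $(S_3)$ used in \cite{BBF}.

\begin{proposition}\label{numcar}
Let $(Z,\Gamma)$ be a klt pair, essentially of finite type over an algebraically closed field, and let $D$ be a $\Q$-divisor on $Z$. Assume that there are $\Q$-divisors $0\le T_j\le N_j$ with $T_j\sim_\Q D$, $N_j\sim_\Q0$ and $\ord_EN_j\to0$ for every divisor $E$ over $Z$. Then $D$ is $\Q$-Cartier.
\end{proposition}

\begin{proof}
We may assume that $Z$ is local. In characteristic 0, let $\pi\colon Y\to Z$ be a projective resolution. In characteristic $p$, let it be a projective alteration with $Y$ regular, carrying a faithful action of a finite group $G$ such that $Y/G\to Z$ is generically purely inseparable \cite[Theorem 7.3]{dJ}. Write $\pi^\circ$ for the pull-back of divisors over a big open subset of $Z$, followed by closure.

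\emph{Step 1: a numerically trivial pull-back.}
For a curve $C$ in a fibre of $\pi$ there is a constant $c_C$ with $T\cdot C\ge-c_C\mult_CT$ for all effective $T$ on $Y$. To see this, blow up points to make $C$ regular. The leading term of an equation of $T$ is then a non-zero section of a symmetric power of the conormal bundle, twisted by $T$.

Apply this to $\pi^\circ T_j$ and to $\pi^*N_j-\pi^\circ T_j$. We find that $\pi^\circ T_j\to0$ in the finite-dimensional space $N^1(Y/Z)$. These classes differ from that of $\pi^\circ D$ by exceptional divisors, which span a rational subspace. So some $\Q$-divisor $D_Y\equiv_Z0$ differs from $\pi^\circ D$ by an exceptional divisor.

In characteristic 0, this says that $D$ is numerically $\Q$-Cartier. On rational singularities such divisors are $\Q$-Cartier \cite[Theorem 5.11]{BdFFU}, so we conclude after spreading out.

In characteristic $p$, average and scale so that $D_Y$ is $G$-invariant and integral. Put $P=\cO_Y(D_Y)$. For a projective morphism of excellent $\mathbb F_p$-schemes, a line bundle that is semi-ample on all fibres is relatively semi-ample \cite[Theorem 1.1]{CT}. So if $P$ is torsion on every fibre, it is torsion, and taking norms shows that $D$ is $\Q$-Cartier. Suppose instead that $P$ is not torsion on the fibre over $z\in Z$.

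\emph{Step 2: cyclic covers.}
Extend the ground field to $k'=\overline{\kappa(z)}$. Let $B_1$ be the local ring of the induced $k'$-point above $z$. Let $n$ be its dimension and $B^h$ its henselisation. Let $Y'$ be a connected component of $Y\times_Z\Spec B^h$, with stabiliser $G'$ and closed fibre $Y_0$. Fix a closed point $y\in Y_0$, and let $v$ be the order of vanishing on $\cO^h_{Y',y}$.

The closure of the powers of $P$ in $\Pic^\tau(Y_0)$ is an algebraic group fixed pointwise by $G'$. It is not torsion, so its identity component is not unipotent. It thus has a point of order $\ell$ for each prime $\ell\nmid p|G|$. By Kummer theory and proper base change, $\Pic(Y')[\ell]=\Pic(Y_0)[\ell]$. So there is a divisor $Q$ on $Y'$ whose class is $G'$-invariant and has order $\ell$.

Let $\chi\in\Frac B^h$ be the norm of an equation of $\ell Q$. Its divisor on $\Spec B^h$ is divisible by $\ell$. Its divisor on $Y'$ is $\ell Q'$, where $Q'\sim p^a|G'|Q\not\sim0$ for some $a$. Hence adjoining $\chi^{1/\ell}$ and normalising gives a local domain
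\[
\tilde B=\textstyle\bigoplus_{i\in\Z/\ell}\tilde B_i,\qquad\tilde B_0=B^h,
\]
which is \'etale over $B^h$ in codimension 1 and embeds in $\cO^h_{Y',y}$. We will bound $\ell$.

\emph{Step 3: an order function.}
Choose a separating basis $x$ in $\cO(Z)$. Take $\omega=dx_1\wedge\dots\wedge dx_n$ and write $I(\dv\omega+\Gamma)=\dv\eta$. The restriction of $v$ to $B_1$ is divisorial. Let $c$ be its log discrepancy, which does not depend on $\ell$. Tame extensions preserve log discrepancies, so Lemma \ref{approx}(2) holds for $v$ on $\tilde B$ with the same constant as on $B_1$.

Let $t$ be a variable and put $\cR=\bigoplus_{i\ge0}\tilde B_it^i=\tilde B[t]^{\mu_\ell}$. Extend $v$ by $v(\sum a_j(t-1)^j)=\min(v(a_j)+j)$. For $0\neq\Phi\in\cR$ and $f\in B_1$ define
\[
\sigma(\Phi)=v(\Phi)-\frac{\deg_t\Phi}{\ell},\qquad
\nu(f)=\sup_{f=\sum\Phi_j(0)}\ \min_j\sigma(\Phi_j).
\]

We claim that $\sigma(\Phi)\le C_\ell(v(\Phi(0))+1)$ for an integer $C_\ell$. By Izumi's theorem, we can choose $C_\ell$ so that each Galois conjugate of $v$ is at most $C_\ell v$ on $\tilde B$. Put $\lambda=C_\ell(v(\Phi(0))+1)$, and let $\mathfrak a\subset\tilde B$ be the sum of the conjugates of the ideal $\{v\ge\lambda\}$. Then $\Phi(0)\notin\mathfrak a$. If $j=v(\Phi)-\lambda$ is positive, then $(t-1)^j$ divides $\Phi$ modulo $\mathfrak a$. By $\mu_\ell$-invariance, so does $(t^\ell-1)^j$. Hence $\deg_t\Phi\ge\ell j$, which proves the claim.

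Thus $\nu$ is an order function with $0\le\hat\nu\le C_\ell v$. The operators $W_m(\cdot)\eta^{d/I}$, extended $t$-linearly, preserve $\cR$ by (W3), and they commute with setting $t=0$. So $\nu$ satisfies $(H_c)$. Lemma \ref{extract} gives a valuation $u\ge\nu$ with $\ld_\omega(u)-u(\eta)/I\le c$.

The restriction of $u$ to the function field of $Z$ satisfies the same inequality. By Corollary \ref{uniform}, $(Z,\Gamma+\eps\dv\eta)$ is klt for some rational $\eps>0$. So $u(\eta)\le c/\eps$ by Lemma \ref{approx}(3). Hence $\ld_\omega(u)\le c'$, with $c'$ independent of $\ell$.

For $0\neq f\in k'[x]$ we get $u(\partial_if)\ge u(f)-c'$. If all $\partial_if$ vanish, then $f$ is a $p$-th power. By induction on the degree, $u(f)\le c'\deg f$.

\emph{Step 4: counting.}
For $i\in\Z/\ell$ choose $b_i\in\tilde B_i$ and $b'_i\in\tilde B_{-i}$ with $0\ne b_ib'_i\in B_1$. For an integer $\lambda\gg0$, consider
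\[
\Phi=\sum_{0\le i<\ell\lambda}f_ib_it^i,\qquad f_i\in k'[x],\quad\deg f_i\le N .
\]
There are at least $\ell\lambda N^n/n!$ unknowns, and $v(\Phi)\ge2\lambda$ imposes at most $(2\lambda)^{n+1}$ linear conditions. So there is a non-zero solution with $N=\lceil c''\lambda\ell^{-1/n}\rceil$, where $c''$ depends only on $n$.

Let $i$ be the least index with $f_i\ne0$. Then $b'_it^{-i}\Phi\in\cR$ has $\sigma\ge\lambda$, so
\[
\lambda\le u(f_ib_ib'_i)\le c'N+u(b_ib'_i).
\]
Letting $\lambda\to\infty$ gives $\ell\le(c'c'')^n$. This is false for large $\ell$.
\end{proof}

\subsection{Canonical and terminal singularities}

\begin{proof}[Proof of Theorem \ref{main}]
We work in the setting of Section \ref{ss:local}.

\emph{Step 1: $K_X+\Delta$ is $\Q$-Cartier on $X_K$.}
Choose a section $g$ of $\cO_X(\lceil\Delta\rceil)$ that generates it at the generic points of $S$ and of $\Delta_S$. The pair $(S,\Delta_S)$ is plt. By Corollary \ref{uniform}, for small rational $\eps_0>0$ the divisor $\Delta_1=\Delta+\eps_0\dv g$ is effective and $(S,\Delta_{1,S})$ is klt.

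Let $T_j$ be given by Proposition \ref{extension} with $\eps=1/j$, and put $N_j=\rho^*\rho_*T_j$. By Lemma \ref{norm}, $\ord_EN_j\to0$ for all $E$. The divisor $\Gamma=\Delta_1+N_j-T_j$ is effective, $K_X+\Gamma\sim_\Q0$, and
\[
\Gamma_S\le\Delta_{1,S}+\tfrac1j\rho^*\rho_*\dv\bar\eta .
\]
For large $j$, the pair $(S,\Gamma_S)$ is klt by Corollary \ref{uniform}. Then $(X_\oK,\Gamma_\oK)$ is klt by Proposition \ref{klt}. By Proposition \ref{numcar}, $K_X+\Delta$ is $\Q$-Cartier on $X_\oK$, hence on $X_K$.

\emph{Step 2: the total space and the index.}
Let $D$ be a multiple of $K_X+\Delta$ by an integer divisible by $I_1$ and $I_2$. At a point of $S$ of codimension at most 2, either $S$ is regular, or $S$ is Gorenstein and $\Delta_S=0$ \cite[Theorem 2.29]{Kol}. So $D$ is Cartier there.

We use Koll\'ar's Lefschetz theorem, which extends work of Bhatt and de Jong; see \cite[Tag 0F2B]{Sta} and \cite{BdJ,Kol16}. It applies to a normal local ring of dimension at least 4 with a dualising complex, and a Cartier divisor of depth at least 2. It says that restriction is injective on the Picard groups of the punctured spectra.

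Suppose that $D$ is Cartier on $X_K$. Applying the theorem at a generic point of the non-Cartier locus shows that this locus is empty. Thus $K_X+\Delta$ is $\Q$-Cartier.

For the index, it remains to show that $D$ is Cartier whenever its Cartier index is prime to $p$. If not, localise at a generic point of the intersection of $S$ with the non-Cartier locus, strictly henselise, and complete. The index one cover of $D$ is then a complete normal local scheme of dimension at least 4. Over the punctured spectrum of $S$ it is a split cover of degree $>1$, because $D_S$ is Cartier. This contradicts Grothendieck's connectedness theorem \cite[XIII.2.1]{SGA}.

\emph{Step 3: the canonical case.}
Suppose that an exceptional divisor $E$ has $a(E,X,\Delta)<0$. After a base change, its local ring is essentially smooth over $R$. At a codimension 1 point of $S$, the scheme $X$ is a regular surface and $\mult\Delta\le1$, so $(X,\Delta)$ is canonical there. Hence the centre of $E$ is not such a point. Proposition \ref{extension} and Lemma \ref{norm} give
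\[
a(E,X,\Delta)\ge-\ord_ET\ge-\eps\,C_E\mult(\rho_*\dv\bar\eta)
\]
for every $\eps>0$, a contradiction.

\emph{Step 4: the terminal case.}
Let $E$ be exceptional over $X$. Choose $h\in A$ vanishing on its centre, with $\bar h\ne0$. Every exceptional divisor $E_0$ over $S$ has $a(E_0,S,\Delta_S)\ge1/I_2$. Therefore
\[
a(E_0,S,\Delta_S)\ge\frac{a(E_0,S,\Delta_S)+1}{I_2+1}.
\]
By Corollary \ref{uniform}, $(S,\Delta_S+\eps\dv\bar h)$ is canonical for small rational $\eps>0$. By Step 3, $a(E,X,\Delta)\ge\eps\ord_Eh>0$.

Steps 3 and 4 apply after every finite base change. This gives the assertions on $X_\oK$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{real}]
Take a log resolution of $(X_k,\Delta_k)$ on which the strict transforms of the components of $\Delta_k$ are disjoint. It shows that the divisors $\Delta'\geq0$ supported on $\Delta$ for which $(X_k,\Delta'_k)$ is a canonical pair form a rational polytope. The terminal ones form an open subset of it. So $\Delta$ is a convex combination of $\Q$-divisors to which Theorem \ref{main} applies, and discrepancies are affine in the boundary.
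\end{proof}

\begin{proof}[Proof of Corollary \ref{fano}]
Theorem \ref{main} gives the assertion on singularities and shows that $K_X$ is $\Q$-Cartier. Nefness passes from $X_k$ to $X_\oK$, and top self-intersection numbers are constant in flat families.
\end{proof}

\section{Jumps of the Cartier index}\label{s:jump}

Let $k$ be algebraically closed, $q=p^e$ and $G=\Z/q$.

Choose positive integers $u_1,\dots,u_e\equiv-1\pmod q$ with $u_{i+1}>pu_i$. The Witt vector $(x^{u_1},\dots,x^{u_e})$ defines a $G$-cover $C_k\to\mathbb P^1_k$. It is ramified at a single point $c_0$, with upper jumps $u_i$. The exponent of the different is $\sum(p^i-p^{i-1})(u_i+1)$, which is divisible by $q$. So $\omega_{C_k}$ has a $G$-invariant generator at $c_0$.

Cyclic covers of smooth projective curves lift to characteristic 0 \cite{OW,Pop}. So this cover lifts to a smooth $G$-cover $C\to\mathbb P^1_R$, for a finite extension $R$ of $W(k)$. The inertia groups of $C_\oK$ generate the cyclic $p$-group $G$, so some point is fixed by $G$. It specialises to $c_0$, and $G$ acts faithfully on its tangent line.

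For a subgroup $H$, the quotient $C/H$ commutes with reduction to $k$. Indeed, at $c_0$ the invariants in the complete local ring are the power series in the norm of a parameter, both over $R$ and over $k$.

\begin{lemma}\label{quotient}
Let $G$ act on a smooth affine $\Z$-scheme $V$. Assume that:
\begin{enumerate}
\item $\cO(V)$ has a $\Z$-basis permuted by $G$;
\item $V$ has a nowhere vanishing $G$-invariant top form;
\item the action on $V_k$ is free in codimension 1;
\item after enlarging $R$, some point of $V(R)$, with reduction $v_0$, is fixed by $G$.
\end{enumerate}
Let $X$ be the localisation of $(V\times C)/G$ at the image of $(v_0,c_0)$. Then $X_k$ is a localisation of $(V_k\times C_k)/G$, the divisor $K_{X_k}$ is Cartier, and $K_X$ has Cartier index $q$.
\end{lemma}

\begin{proof}
Let $C^\circ$ be a $G$-stable affine neighbourhood of $c_0$. By (1), $\cO(V\times C^\circ)^G$ is a direct sum of modules $\cO(C^\circ)^H$, so it commutes with reduction to $k$.

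By (3), the quotient maps are \'etale in codimension 1. By (2), $\omega_{V_k\times C_k}$ has an invariant generator at $(v_0,c_0)$, so $K_{X_k}$ is Cartier. The norm of a local generator of $\omega_{V\times C}$ shows that $qK_X$ is Cartier.

By (2) and (4), there is a fixed point in characteristic 0, specialising to $(v_0,c_0)$, at which $G$ acts faithfully on the fibre of the canonical bundle. So no smaller multiple of $K_X$ is Cartier.
\end{proof}

For a divisor $E$ over $W=V_k\times C_k$, let $E'$ be the induced divisor over $W/G$. Let $e_E$ be the ramification index and $d_E$ the exponent of the different. Then
\begin{equation}\label{hurwitz}
e_E\,a(E',W/G)=a(E,W)-d_E .
\end{equation}
The next two examples prove Theorem \ref{jump}.

\begin{example}
Let $V$ be the sum of $N$ copies of the regular representation of $G$, with $N>q$ even. Lemma \ref{quotient} applies. We check that $W/G$ is terminal.

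Let $E$ be exceptional. For $1\ne\sigma\in G$, the fixed locus of $\sigma$ in $V_k$ is a linear subspace of codimension at least $N$. Let $m_\sigma$ be the order of its ideal along $E$, and put $m=\max m_\sigma$. A general linear form $y$ has $\ord_E(y-\sigma y)=m_\sigma$ for all $\sigma\neq1$. The different divides $\prod_{\sigma\ne1}(y-\sigma y)$, so $d_E\le(q-1)m$. On the other hand, $a(E,W)\ge\max\{1,Nm-1\}$. So $a(E',W/G)>0$ by \eqref{hurwitz}.
\end{example}

\begin{example}
Let $q=p\in\{2,3,5\}$. For $p=2$ and $p=3$ take $V=\mathbb G_m^2$, with the actions $(x,y)\mapsto(x^{-1},y^{-1})$ and $(x,y)\mapsto(y,x^{-1}y^{-1})$ respectively. For $p=5$ take
\[
V=\Spec\Z[x_i:i\in\Z/5]/(x_{i-1}x_{i+1}-x_i-1),
\]
with the cyclic shift. This is the cluster variety of type $A_2$. It is covered by the five tori $\{x_ix_{i+1}\ne0\}$, and the form $d\log x_i\wedge d\log x_{i+1}$ does not depend on $i$. The distinct monomials $x_i^ax_{i+1}^b$ form a basis of $\cO(V)$. The fixed points have all coordinates equal to a root of $x^2-x-1$. So Lemma \ref{quotient} applies in all three cases. For $p=2$, the special fibre is the terminal 3-fold $\mathbb G_m^3/\{\pm1\}$ of Totaro \cite{Tot}.

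The surface $V_k/G$ is canonical (compare \cite{Art}). To see this, let $\overline V$ be a smooth equivariant compactification of $V_k$ and put $Q=\overline V/G$. Then $H^2(Q,\cO_Q)=0$, because the rational surface $\overline V$ has no non-zero 2-form. A resolution of $Q$ is separably unirational, hence rational, so it has $H^1(\cO)=0$. By the Leray spectral sequence, $Q$ has rational singularities. As $K_{V_k/G}$ is Cartier, those on $V_k/G$ are Du Val.

Now let $v=\ord_E$, and let $v_1$ be its restriction to $k(V)$. The trace description of the different gives
\[
d_E-e_E+1=\delta(v),\qquad
\delta(v):=\inf_{f\ne0}\Big(v\big(\textstyle\sum_{\sigma}\sigma f\big)-\displaystyle\min_\sigma v(\sigma f)\Big).
\]
So \eqref{hurwitz} reads $\ld(v,W/G)=\ld(v,W)-\delta(v)$. The same formula holds for $v_1$ on $V_k$. We have $\delta(v)\le\delta(v_1)$, since the first infimum is taken over a larger field. Also $\ld(v,W)\ge\ld(v_1,V_k)$, as one sees by adding a local coordinate of $C_k$ to a separating basis.

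If $v_1$ is non-trivial, then $\ld(v,W/G)\ge\ld(v_1,V_k/G)>0$. If $v_1$ is trivial, then $\delta(v)=0$ and again $\ld(v,W/G)>0$. So $X_k$ is klt. Since $K_{X_k}$ is Cartier, $X_k$ is canonical.
\end{example}

\end{document}
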